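\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Dpin}{\Delta_{\mathrm{pin}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\mult}{mult}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\title[Distances over Prime Fields]{On the Erd\H os--Falconer Distance Problem over Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Erd\H os--Falconer distance conjecture over prime fields, in the plane and hence in every even dimension. A set $A\subseteq\F_p^2$ misses $O(p^2\log^2p/|A|)$ distances, so it determines almost all of them once $|A|$ is large compared with $p\log^2p$. The previous threshold, even for a positive proportion, was $p^{5/4}$.
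For pinned distances we improve the known bounds below $p^{5/4}$, without lowering that threshold. In particular, if $\F$ has characteristic $p$, then a set $A\subset\F^2$ with $|A|\le p$, not on an isotropic line, has a pin with at least $|A|^{5/6-o(1)}$ distances.
\end{abstract}

\maketitle

\section{Introduction}

Falconer asked whether a compact subset of $\R^2$ of dimension greater than $1$ has a distance set of positive measure. Guth, Iosevich, Ou and Wang \cite{GIOW} proved this for dimension greater than $5/4$, and a full solution has recently been announced \cite{OAI1}.

The finite field version of the question is due to Iosevich and Rudnev \cite{IR}. Let $\F$ be a field of odd characteristic $p$. For $x,y\in\F^2$ and a finite set $A\subseteq\F^2$, put
\[
d(x,y)=(x_1-y_1)^2+(x_2-y_2)^2,\qquad \Delta(A)=|\{d(a,b):a,b\in A\}|.
\]
We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $X\le CY$ for an absolute constant $C$. The \emph{Erd\H os--Falconer conjecture} over $\F_p$ says that $\Delta(A)\ge c(\varepsilon)p$ whenever $|A|\ge p^{1+\varepsilon}$.

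The exponent $3/2$ of \cite{IR} was lowered to $4/3$ in \cite{CEHIK,BHIPR}. Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS} reached $5/4$, and showed that $\Delta(A)=(1-o(1))p$ if $|A|/p^{5/4}\to\infty$.

Two recent advances have changed the available tools. Lewko \cite{Lewko} proved the Szemer\'edi--Trotter theorem in arbitrary fields; the prime field case was found independently by Miao and Xie \cite{MX}. Pham, Shen, Tran and Xue \cite{PSTX} then proved a Guth--Katz theorem for fewer than $p^2/6$ lines in $\F^3$, and deduced that
\[
\Delta(A)\gg \frac{p}{\log(2+p^2/|A|)}\qquad\text{if } A\subseteq \F_p^2,\ |A|\ge Cp\log p .
\]
This misses the conjecture by a factor $\log p$ in the conclusion. As far as we know, $p^{5/4}$ has remained the best threshold for a positive proportion of the distances. We prove the conjecture, with the threshold $p\log^2p$ and with an asymptotically full proportion of the distances.

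\medskip
The results of \cite{MPPRS} hold for the smaller, \emph{pinned}, count
\[
\Dpin(A)=\max_{b\in A}|\{d(a,b):a\in A\}|.
\]
Over the reals, the bound $\Dpin(A)\ge|A|^{1-o(1)}$ has been announced in \cite{OAI2}. In positive characteristic, the work begun by Bourgain, Katz and Tao \cite{BKT} led to the exponent $2/3$ in \cite{MPPRS}, by way of the bound $O(|A|^{7/3})$ for the number of isosceles triangles. It was observed in \cite[Remark 8.12]{Le} and \cite[Section 2.3]{PLSTX} that Lewko's theorem replaces $7/3$ by $11/5$. This gives $\Dpin(A)\gg|A|^{4/5}$ for $|A|\le p^{5/4}$, the best pinned bound of which we are aware. We raise the exponent to $5/6$ for $|A|\le p$, and over $\F_p$ we improve on $|A|^{4/5}$ all the way up to $p^{5/4}$.

\section{Results and discussion of techniques}

\subsection{Main results}
We begin with large sets.

\begin{thm}[Erd\H os--Falconer over $\F_p$]\label{thm:main}
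Every non-empty $A\subseteq\F_p^2$ satisfies
\[
p-\Delta(A)\ll\frac{p^2\log^2p}{|A|}.
\]
In particular, $\Delta(A)\ge p/2$ if $|A|\ge Cp\log^2p$ for a suitable absolute constant $C$, and $\Delta(A)=(1-o(1))p$ if $|A|/(p\log^2p)\to\infty$. The same holds for the distance defined by any non-degenerate binary quadratic form.
\end{thm}

Only the power of the logarithm in this threshold can be improved, since a square grid of $n$ points, reduced modulo $p$, has $O(n/\sqrt{\log n})$ distances. The extraction argument of Pham, Shen and Xue \cite{PSX} carries the theorem to even dimensions.

\begin{cor}\label{cor:even}
Let $Q$ be a non-degenerate quadratic form on $\F_p^{2m}$, and let $A\subseteq\F_p^{2m}$ with $1\le|A|\le p^{m+1}$. Then all but $O(p^{m+1}\log^2p/|A|)$ elements of $\F_p$ have the form $Q(a-b)$ with $a,b\in A$.
\end{cor}

Our pinned results concern sets of intermediate and small size.

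\begin{thm}[Pinned distances over $\F_p$]\label{thm:pinFp}
If $A\subseteq\F_p^2$ and $p\log^2p\le|A|\le p^{5/4}$, then
\[
\Dpin(A)\gg|A|^{2/3}p^{1/6}.
\]
\end{thm}

\begin{thm}[Pinned distances over $\F$]\label{thm:pinF}
Let $A\subset\F^2$ with $2\le|A|\le p$. Unless $A$ lies on an isotropic line,
\[
\Dpin(A)\gg|A|^{5/6}(\log|A|)^{-2/3}.
\]
\end{thm}

We stress that Theorem~\ref{thm:main} is not a pinned statement. We have not been able to prove the pinned Erd\H os--Falconer conjecture, nor to lower the threshold $p^{5/4}$ of \cite{MPPRS} for $\Dpin(A)\gg p$.

\subsection{Discussion of techniques}
Write
\[
S_r=\{(a,b)\in A^2:d(a,b)=r\},\qquad \nu_A(r)=|S_r|,\qquad \cE(A)=\sum_{r\ne0}\nu_A(r)^2 .
\]
Theorem~\ref{thm:main} comes from a version of the energy bound of Guth and Katz \cite{GK} in which the main term is exact.

\begin{thm}\label{thm:var}
If $A\subseteq\F_p^2$ and $|A|\ge p$, then, for any non-degenerate binary form,
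\[
\sum_{r\ne0}\Big(\nu_A(r)-\frac{|A|^2}{p}\Big)^2\ll|A|^3\log^2|A| .
\]
\end{thm}

The sets $\F_p\times\{1,\dots,k\}$, with $k/p$ small, show that the power $|A|^3$ is sharp. The pinned theorems come from a bound on the number of isosceles triangles. Put
\[
\cT(B,A)=|\{(b,a,a')\in B\times A^2:d(b,a)=d(b,a')\ne0\}| .
\]

\begin{thm}\label{thm:iso}
Let $A\subseteq\F^2$ and $n=|A|$. If $2\le n\le p$, then $\cT(A,A)\ll n^{13/6}\log^{2/3}n$. If $\F=\F_p$ and $p\le n\le p^{4/3}$, then
\[
\cT(A,A)\ll\frac{n^3}{p}+\frac{n^{7/3}}{p^{1/6}}+n^{13/6}\log^{1/3}n .
\]
\end{thm}

Following Elekes and Sharir \cite{ES}, we turn $A\times A$ into a family of $n^2$ lines in $\F_p^3$. An average point lies on $k^2$ of them, where $k=n/p$, and Theorem~\ref{thm:var} amounts to a bound on the variance of this number. There are three steps.

The first is a zero estimate: a polynomial of low degree in a point and a slope vanishes on few of the lines. Slope variables were introduced in \cite{Lewko,MX} and used in three dimensions in \cite{PSTX}. Our estimate uses the product structure of $A\times A$, and a multiplicity argument borrowed from transcendence theory \cite{Phil}. It needs the degree to be less than $p$, but it does not restrict the number of lines.

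The second step is degree reduction, as in \cite{GK}. It bounds the number of points lying on many more than $k^2$ lines. It also shows that, at a typical point, the lines do not crowd on a cone of low degree.

The third step treats the points on $O(k^2)$ lines, where no constant factor may be lost. We use the method of multiplicities \cite{DKSS}, which Chao and Yu \cite{CY} have applied with a sharp constant to Nikodym sets, under an algebraic spreadness hypothesis. Our lines need not be spread in that sense. We therefore interpolate a \emph{vector} of polynomials, and let each line constrain one generic linear combination of its entries. In the absence of crowded cones, these constraints have full rank at each point.

Theorem~\ref{thm:iso} follows the bisector energy method of \cite{LP,MPPRS}, with Lewko's theorem and our energy bounds as inputs. As in Lund \cite{Lund}, we first discard pairs of points on a rich line or circle.

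\section{Preliminaries}

We may assume throughout that $p$ exceeds any given absolute constant. Curves are taken over the algebraic closure $\Fb$. We write $n=|A|$, $k=n/p$ and $x_+=\max(x,0)$.

\subsection{Isotropic coordinates}
After a change of basis and a rescaling of distances, a non-degenerate binary form is $Q(x)=x_1^2-\eta x_2^2$ with $\eta\ne0$. From now on $d(x,y)=Q(x-y)$. Fix $\iota\in\Fb$ with $\iota^2=\eta$, and put $z_x=x_1+\iota x_2$ and $w_x=x_1-\iota x_2$, so that $Q=zw$. The \emph{isotropic lines} are those on which $z$ or $w$ is constant. The rotations about the origin are $(z,w)\mapsto(uz,w/u)$. The reflections are $(z,w)\mapsto(uw+\tau,(z-\tau)/u)$, with axis $z=uw+\tau$. In both cases $u\ne0$.

\subsection{The Elekes--Sharir lines}
Identify $(y,v)\in\Fb^2\times\Fb^2$ with the line $\{(t,y+tv)\}\subset\Fb^3$, and call $v$ its \emph{slope}. To points $a,c$ of the plane we attach the line $\ell_{ac}$ with
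\[
y=(a_1+c_1,\ a_2-c_2),\qquad v=(\eta(a_2+c_2),\ a_1-c_1).
\]
The map $(a,c)\mapsto(y,v)$ is a linear bijection, and $y_1v_2-y_2v_1=Q(a)-Q(c)$. A point $\xi=(t,x)$ lies on $\ell_{ac}$ precisely when
\begin{equation}\label{eq:line}
z_x=(1+\iota t)z_a+(1-\iota t)w_c,\qquad w_x=(1-\iota t)w_a+(1+\iota t)z_c .
\end{equation}
Call $\xi$ \emph{proper} if $\iota t\ne\pm1$. In that case \eqref{eq:line} reads $c=h_\xi(a)$, where $h_\xi$ is an isometry which exchanges the two isotropic directions, and $\xi$ is determined by $h_\xi$. (Such orientation-reversing isometries are also used in \cite{PSTX}.)

Let $\cL=\{\ell_{ac}:a,c\in A\}$, and let $N(\xi)$ be the number of lines of $\cL$ through $\xi$. Note that $N(\xi)\le n$ at proper points.

\begin{lem}\label{lem:ES}
With sums over proper points $\xi\in\F^3$, we have
\[
\cE(A)\le n^3+\sum_\xi N(\xi)(N(\xi)-1),
\]
and, if $\F=\F_p$,
\[
\sum_{r\ne0}\big(\nu_A(r)-n^2/p\big)^2\le5n^3+\sum_\xi(N(\xi)-k^2)^2 .
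\]
\end{lem}

\begin{proof}
If $d(a,a')=d(c,c')\ne0$, then $\ell_{ac}$ and $\ell_{a'c'}$ are distinct, and $y-y'$, $v-v'$ are linearly dependent. At most $n^3$ quadruples have $v=v'$. For the others the lines meet, and by \eqref{eq:line} they meet at a proper point, since $d(a,a')\ne0$. This proves the first bound.

Over $\F_p$, the mean of $N$ on each plane $t=\text{const}$ is $k^2$, so $\sum N^2\le\sum(N-k^2)^2+n^4/p$. The left side of the second bound is at most $\cE(A)-n^4/p+2n^2\nu_A(0)/p$, and $\nu_A(0)\le2pn$.
\end{proof}

\subsection{Regular sets}
An irreducible plane curve $\Gamma$ is of the \emph{first kind} if its equation has $\deg_z\ge\deg_w$, and of the \emph{second kind} otherwise. For real $e\geq1$, we say that $A$ is \emph{$e$-regular} if
\begin{itemize}
\item $A$ lies on a curve $\cC$ of degree at most $e$ whose components are all of the same kind, and
\item $|A\cap\Gamma|\le K\deg\Gamma$ for every curve $\Gamma$, where $K=2n/e$.
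\end{itemize}
Some curve of degree at most $\sqrt{2n}$ contains $A$, so $e\le\sqrt{8n}$, that is $e\le4K$. If $\F=\F_p$, then $e\ge k$, because $\cC$ has at most $ep$ points in $\F_p^2$.

\begin{lem}\label{lem:reg}
A set of $n$ points can be partitioned into $O(\log2n)$ regular sets.
\end{lem}

\begin{proof}
Repeatedly choose an irreducible curve which maximises the number of remaining points on it divided by its degree, and remove those points. The maxima lie in $[1,n]$ and do not increase. Group the removed points according to the kind of the curve and the interval $(2^{j-1},2^j]$ containing the maximum. Each group is regular, with $K=2^j$.
\end{proof}

\subsection{Polynomials vanishing on lines}
Let $\cP(D,\kappa)$ be the space of polynomials $F(\xi,v)$ over $\Fb$ of degree at most $D$ in $\xi\in\Fb^3$ and at most $\kappa$ in $v\in\Fb^2$. Then
\begin{equation}\label{eq:dim}
\dim\cP(D,\kappa)\ge(D+1)^3(\kappa+1)^2/12 .
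\end{equation}
We say that $F$ \emph{vanishes on} the line $(y,v)$ if $F(t,y+tv,v)$ is the zero polynomial in $t$. This amounts to at most $D+1$ linear conditions. The following zero estimate is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:zero}
Let $A\subset\F^2$ be $e$-regular and $0\le\kappa\le D<p$. A non-zero $F\in\cP(D,\kappa)$ vanishes on
\[
O\big(D(\kappa+1)n+\kappa n^2/e\big)
\]
lines of $\cL$.
\end{prop}

\subsection{Incidence geometry and other tools}
The next two theorems are needed only for the pinned results.

\begin{thm}[{Lewko \cite[Theorem 1]{Lewko}}]\label{thm:ST}
The number of incidences between $m$ points and $l$ lines in $\F^2$ is $O((ml)^{2/3}+m+l+ml/p)$.
\end{thm}

\begin{thm}[{Rudnev \cite[Theorem 3*]{Rud}, in the form used in \cite{MPPRS}}]\label{thm:PP}
Take $M\ll p^2$ points, $M$ planes and a finite set of forbidden lines in $\F^3$. Suppose that every other line contains at most $\mu$ of the points and lies in at most $\mu$ of the planes. Then there are $O(M^{3/2}+\mu M)$ incident point-plane pairs for which no forbidden line both contains the point and lies in the plane.
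\end{thm}

We also use two classical facts. The \emph{Schwartz--Zippel lemma with multiplicities} \cite{DKSS} says that a non-zero polynomial $G$ in three variables, over any extension of $\F_p$, satisfies
\begin{equation}\label{eq:SZ}
\sum_{\xi\in\F_p^3}\mult_\xi G\le p^2\deg G .
\end{equation}
\emph{Edmonds' theorem} \cite{Edm} says that a finite family $S$ of vectors in a space of dimension $V$ contains $R$ disjoint bases, provided that $|S\setminus S'|\ge R(V-\operatorname{rank}S')$ for every $S'\subseteq S$.

\section{Rich points and crowded cones}

In this section $A\subset\F^2$ is $e$-regular. We prove two estimates, in which $C_1$ and $C_2$ are large absolute constants.

\begin{prop}\label{prop:rich}
If $m\ge\max(2,C_1k^2)$, then $O(n^3/m^2)$ proper points have $N(\xi)\ge m$.
\end{prop}

Together with Lemma~\ref{lem:ES} and a dyadic summation, this shows that regular sets satisfy
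\begin{equation}\label{eq:small}
\cE(A)\ll n^3\log2n\qquad\text{if }n\le p/\sqrt{C_1}.
\end{equation}

Let $S(\xi)$ be the set of slopes of the lines of $\cL$ through $\xi$. Define the \emph{crowding} at $\xi$ by
\[
\delta(\xi)=\max_\Gamma\big(|S(\xi)\cap\Gamma|-C_2k\deg\Gamma\big),
\]
where $\Gamma$ runs over all curves in the slope plane, including reducible ones and the empty one.

\begin{prop}\label{prop:cones}
If $\F=\F_p$ and $k\ge2$, then $\sum_{\xi\in\F_p^3}\delta(\xi)\ll p^3k\log k$.
\end{prop}

\subsection{Degree reduction}
Let $c\le1/16$ be a small positive absolute constant. Given $k\le\Lambda\le e$ and $0<\theta\le1$, put
\[
\kappa=\lfloor c\theta\Lambda\rfloor,\qquad D=\Big\lfloor\frac{c\theta n}{\kappa+1}\Big\rfloor,\qquad q=\frac{c^2\theta}{24}.
\]
Then $D\le\theta n$ and $D<n/\Lambda\le p$. Also $\kappa\le D$, because if $\kappa\ge1$ then $c\theta n/(\kappa+1)\ge n/(2\Lambda)\ge\Lambda/16\ge\kappa$.

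Let $\cL'\subseteq\cL$ have at most $\theta n^2$ lines, and sample them independently with probability $q$. Fix an integer $J\ge1$. Say that $\ell\in\cL'$ is \emph{forced} at $\xi\in\ell$ if the following holds: every polynomial of degree less than $\kappa+J$ which vanishes at the slopes of the sampled lines through $\xi$, other than $\ell$, also vanishes at the slope of $\ell$. Let $\pi(\xi,\ell)$ be the probability of this event.

\begin{lem}\label{lem:DR}
All but at most $\theta n^2/2$ lines $\ell\in\cL'$ satisfy
\begin{equation}\label{eq:light}
\sum_{\xi\in\ell}\pi(\xi,\ell)\le40(1+D/J).
\end{equation}
\end{lem}

\begin{proof}
Suppose that more than $\theta n^2/2$ lines violate \eqref{eq:light}. For a fixed line, the events at different points depend on disjoint sets of lines, so they are independent. By Chebyshev's inequality, a violating line is forced at more than $D/J$ points with probability at least $9/10$. Hence, with probability at least $4/5$, this happens for more than $\theta n^2/4$ lines. With probability at least $1/2$, the sample has at most $2q\theta n^2$ lines. Fix a sample with both properties.

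Since $(D+1)(\kappa+1)>c\theta n$, it follows from \eqref{eq:dim} that some non-zero $F\in\cP(D,\kappa)$ vanishes on all sampled lines. At a point $\xi$, expand
\[
F(\xi+\tau(1,v),v)=\sum_j\tau^jF_j(v),\qquad\deg F_j\le\kappa+j .
\]
Each $F_j$ vanishes at the slopes of the sampled lines through $\xi$. So if $\ell$ is forced at $\xi$, the restriction of $F$ to $\ell$ has a zero of order at least $J$ there. Therefore $F$ vanishes on more than $\theta n^2/4$ lines. Proposition~\ref{prop:zero} allows only $O(c\theta n^2)$, a contradiction for small $c$.
\end{proof}

We use the lemma to remove all the lines, in $O(\log2n)$ stages $\theta=1,\frac12,\frac14,\dots$. The parameter $\Lambda$ is fixed, while $J$ may depend on $\theta$. Let $\cL_1=\cL$. At stage $\theta$, apply the lemma to $\cL_\theta$, remove the lines satisfying \eqref{eq:light}, and call the rest $\cL_{\theta/2}$. Thus $|\cL_\theta|\le\theta n^2$, and
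\begin{equation}\label{eq:stage}
\sum_{\ell\text{ removed at stage }\theta}\ \sum_{\xi\in\ell}\pi(\xi,\ell)\ll\theta n^2\Big(1+\frac{\min(\theta n,\,n/\Lambda)}{J}\Big).
\end{equation}
Let $N_\theta(\xi)$ count the lines of $\cL_\theta$ through $\xi$. If $\kappa=0$ and $J=1$, one sampled line through $\xi$ forces all the others. In that case
\begin{equation}\label{eq:one}
\pi(\xi,\ell)\gg\min(1,\theta N_\theta(\xi))\qquad\text{whenever }N_\theta(\xi)\ge2 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:rich}}
Let $X$ be the set of points to be counted. We may assume that $m\le n$.

\smallskip
\textbf{Case 1:} $m\le2e^2$. Take $\Lambda=\sqrt{m/C_1}$, so that $k\le\Lambda\le e$. Call a stage \emph{coarse} if $\theta^{3/4}\Lambda\ge1$, and then take $J=\lfloor\theta^{3/4}\Lambda\rfloor$. At the other stages $\kappa=0$, and we take $J=1$.

At most $(\kappa+J)^2$ sampled lines through a point $\xi$ fail to be forced there, since the polynomials witnessing these failures are linearly independent. Whether $\ell$ is forced is independent of whether it is sampled. Taking expectations gives $q\sum_{\ell\ni\xi}(1-\pi(\xi,\ell))\le(\kappa+J)^2$. So at a coarse stage, $O(\theta^{1/2}\Lambda^2)$ lines through $\xi$ have $\pi(\xi,\ell)<1/2$. For large $C_1$, the total over the coarse stages is at most $m/4$.

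Let $\xi\in X$. At least $m/2$ lines through $\xi$ are removed at stages when $N_\theta(\xi)\ge\max(2,m/2)$. Hence at least $m/4$ lines are removed either at a coarse stage with $\pi(\xi,\ell)\ge1/2$, or at another stage with $\pi(\xi,\ell)\gg\min(1,\theta m)$, by \eqref{eq:one}. Now \eqref{eq:stage} gives
\[
m|X|\ll\sum_{\theta}\theta n^2\Big(1+\frac{n}{\theta^{3/4}\Lambda^2}\Big)+\sum_{\theta<\Lambda^{-4/3}}\theta n^2(1+\theta n)\Big(1+\frac1{\theta m}\Big)\ll\frac{n^3}{m}.
\]

\smallskip
\textbf{Case 2:} $m>2e^2$. From $n\ge m\ge C_1n^2/p^2$ and $e\le\sqrt{8n}$ we get $e<p$. Let $\xi\in X$. By B\'ezout's theorem, at least $m/2$ of the points $a\in A\cap h_\xi^{-1}(A)$ lie on a common component $\Gamma$ of $\cC$ and $h_\xi^{-1}(\cC)$. It suffices to show that there are $O(n^2)$ such triples $(\xi,\Gamma,a)$, for then $|X|\ll n^2/m\le n^3/m^2$.

The curves $\Gamma$ and $h_\xi(\Gamma)$ are of the same kind, so $\Gamma$ is not an isotropic line. Given $(\Gamma,a)$, there are at most $Ke=2n$ choices for the pair $(h_\xi(\Gamma),h_\xi(a))$. Each choice determines $h_\xi$ up to the group $G_{\Gamma,a}$ of rotations about $a$ which preserve $\Gamma$.

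If $\Gamma$ is a line, then $|G_{\Gamma,a}|=2$. Otherwise $G_{\Gamma,a}$ is non-trivial for at most one $a$. Indeed, the commutator of non-trivial rotations about two different points is a non-trivial translation. Its orbits consist of $p>\deg\Gamma$ collinear points, so it cannot preserve $\Gamma$. For the exceptional $a$ we have $|G_{\Gamma,a}|\le2\deg\Gamma$, since the group acts freely on the intersection of $\Gamma$ with a general circle centred at $a$. Hence $\sum_{\Gamma,a}|G_{\Gamma,a}|\le2Ke+2e\ll n$, as required.\qed

\subsection{Proof of Proposition~\ref{prop:cones}}
Take $\Lambda=k$, $J=\lceil\theta k\rceil$ and $C_2=384/c^2$. Let $\ell$ be removed at stage $\theta$. Call an incidence $(\xi,\ell)$ \emph{crowded} if the slope of $\ell$ lies on an irreducible curve $\Gamma$ containing the slopes of more than $C_2k\deg\Gamma$ lines of $\cL_\theta$ through $\xi$. An irreducible curve $\Gamma$ carries the slopes of at most $C_2k\deg\Gamma$ incidences at $\xi$ which are not crowded. So there are at least $\delta(\xi)$ crowded incidences at $\xi$.

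Consider a crowded incidence with $\theta k\ge1$. The expected number of sampled lines through $\xi$, other than $\ell$, with slope on $\Gamma$ is at least $8\theta k\deg\Gamma$. By Chebyshev's inequality, with probability at least $1/2$ there are at least $4\theta k\deg\Gamma>(\kappa+J)\deg\Gamma$ of them, and then $\ell$ is forced by B\'ezout's theorem. Thus $\pi(\xi,\ell)\ge1/2$. If $\theta k<1$, then $\pi(\xi,\ell)\gg\theta k$ by \eqref{eq:one}. Therefore \eqref{eq:stage} gives
\[
\sum_\xi\delta(\xi)\ll\sum_{\theta\ge1/k}\theta n^2\Big(1+\frac{p}{\theta k}\Big)+\sum_{\theta<1/k}\frac{n^2(1+\theta n)}{k}\ll p^3k\log k.\qed
\]

\section{Proofs of Theorems~\ref{thm:var} and~\ref{thm:main} and of Corollary~\ref{cor:even}}

Now $\F=\F_p$. The main task is the following estimate.

\begin{prop}\label{prop:var}
If $A\subseteq\F_p^2$ is regular and $n\ge p/\sqrt{C_1}$, then
\[
\sum_{\xi\in\F_p^3\ \mathrm{proper}}(N(\xi)-k^2)^2\ll n^3\log2n .
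\]
\end{prop}

We first derive the theorems from it.

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $\chi$ be a non-trivial additive character of $\F_p$, and use unnormalised Fourier transforms. For a function $f$ on $\F_p$, put $\Var f=\min_\alpha\sum_{r\ne0}|f(r)-\alpha|^2$. This is the squared distance from $f$ to the span of $1$ and $1_{\{0\}}$, so
\[
\Var f=p^{-1}\min_\beta\sum_{s\ne0}|\widehat f(s)-\beta|^2 .
\]
Let $M_A(r)$ be the sum of $|\widehat{1_A}(\zeta)|^2$ over those $\zeta\in\F_p^2$ with $\zeta_1^2-\zeta_2^2/\eta=r$. Evaluating Gauss sums gives, for $s\ne0$ and with a sign independent of $s$,
\[
\sum_r\nu_A(r)\chi(sr)=\pm p^{-1}\sum_rM_A(r)\chi\big(-r/(4s)\big).
\]
Hence $\Var\nu_A=p^{-2}\Var M_A$. Define $\|A\|^4=p^{-2}\sum_{r\ne0}M_A(r)^2$. Since $\sum_rM_A(r)=p^2n$,
\[
\Var\nu_A\le\|A\|^4\le\Var\nu_A+2pn^2 .
\]
Moreover $\|A\|$ is a mixed $\ell^4(\ell^2)$ seminorm of $\widehat{1_A}$, so it is subadditive over disjoint unions.

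Partition $A$ into $O(\log n)$ regular sets $A_j$ of sizes $n_j$. By \eqref{eq:small}, or by Proposition~\ref{prop:var} and Lemma~\ref{lem:ES}, we have $\Var\nu_{A_j}\ll n_j^3\log n$. As $n\ge p$, H\"older's inequality gives
\[
\Var\nu_A\ll\Big(\sum_j\big(n_j^{3/4}\log^{1/4}n+p^{1/4}n_j^{1/2}\big)\Big)^4\ll n^3\log^2n .
\]
Finally, the mean of $\nu_A$ on $\F_p\setminus\{0\}$ is $n^2/p+O(n)$, because $\nu_A(0)\le2pn$. Replacing the mean by $n^2/p$ costs $O(pn^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound is trivial for $n<p$. Otherwise, each missing distance contributes $n^4/p^2$ to the sum in Theorem~\ref{thm:var}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
We include the reduction to the plane, which is due to \cite{PSX}. Let $m\ge2$. For $s\ne0$, the matrix $\chi(sQ(a-b))$ has operator norm $p^m$. So at most $n^2/p+p^mn\le2p^mn$ pairs in $A^2$ have $Q(a-b)=0$.

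Choose a totally isotropic subspace $U$ of dimension $m-1$ uniformly at random. There are at least $(p^m+1)(p^{m-1}-1)$ non-zero isotropic vectors, so by Witt's theorem each lies in $U$ with probability at most $p^{-m}$. Thus, for some $U$, at most $3n$ pairs have $a-b\in U$, and $A$ meets at least $n/3$ cosets of $U$. One coset of $U^\perp$ contains at least $n/(3p^{m-1})$ of these. The distances between them are given by the non-degenerate binary form on $U^\perp/U$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Preliminary lemma: generic conditions at a point}
Fix the integer $R=\lceil32C_2^2\rceil$. Give each $\ell\in\cL$ a vector $\omega_\ell$ of $R$ indeterminates, all independent, and let $\Omega$ be the field they generate over $\Fb_p$. Write $v_\ell$ for the slope of $\ell$, and put
\[
V_j=\binom{j+2}{2},\qquad\rho(\xi)=\sqrt{2N(\xi)/R},\qquad\rho_0=k\sqrt{2/R}.
\]
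If $\Av$ denotes the average over all $\xi\in\F_p^3$, then $\Av\rho^2=\rho_0^2$.

\begin{lem}\label{lem:local}
Let $j\ge\rho_0/4$ be an integer with $N(\xi)-\delta(\xi)\ge RV_j$. If $P\in\Omega[v_1,v_2]^R$ has degree at most $j$, and $\omega_\ell\cdot P(v_\ell)=0$ for all $\ell\in\cL$ through $\xi$, then $P=0$.
\end{lem}

\begin{proof}
For a set $S'$ of slopes, let $h_j(S')$ be the number of independent conditions which it imposes on polynomials of degree at most $j$. It is enough to find $R$ disjoint subsets of $S(\xi)$ with $h_j=V_j$. For then, specialising $\omega_\ell$ to the $i$th coordinate vector on the $i$th subset gives a system of full rank, so the generic system has full rank too. By Edmonds' theorem and the hypothesis, it is enough to prove that
\begin{equation}\label{eq:sub}
|S'|\le\delta(\xi)+Rh_j(S')\qquad\text{if }S'\subseteq S(\xi),\ h_j(S')<V_j .
\end{equation}

Let $g$, of degree $b$, be the greatest common divisor of the polynomials of degree at most $j$ vanishing on $S'$. Let $Z=S'\setminus\{g=0\}$. Those polynomials are precisely the products $gf$, where $f$ has degree at most $j-b$ and vanishes on $Z$. Hence
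\[
h_j(S')=V_j-V_{j-b}+h_{j-b}(Z).
\]
We have $V_j-V_{j-b}\ge bj/2$ and $Rj\ge2C_2k$, so
\[
|S'\setminus Z|\le\delta(\xi)+C_2kb\le\delta(\xi)+R(V_j-V_{j-b}).
\]
It remains to check that $|Z|\le4h_{j-b}(Z)$. If $Z$ is non-empty, it lies on two curves of degree at most $j-b$ with no common component. As a subset of such a complete intersection, it imposes independent conditions in degree $2(j-b)$. So the $|Z|$ standard monomials of its ideal, in a graded order, have degree at most $2(j-b)$. Halving both exponents and rounding down maps them, at most four-to-one, to standard monomials of degree at most $j-b$. There are $h_{j-b}(Z)$ of the latter, and \eqref{eq:sub} follows.
\end{proof}

\subsection{Interpolation with multiplicities}

\begin{claim}\label{claim}
Let $A$ be regular and $k\ge2$. Let $\kappa_1>\kappa_0\ge\rho_0/3$ be integers. If
\begin{equation}\label{eq:hyp}
\Av\sum_{j=\kappa_0+1}^{\kappa_1}(j^2-\rho^2)_+\ge2\kappa_1^2,
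\end{equation}
then $\Av\max(\kappa_0,\rho)\le\kappa_1+O(\log k)$.
\end{claim}

\begin{proof}
Let $s_\xi$ be the least integer $s\in[\kappa_0,\kappa_1]$ with $s+1\ge\rho(\xi)$, or $\kappa_1$ if there is none. We look for a non-zero $G\in\Omega[t,x_1,x_2]^R$ of degree less than $\kappa_1p$ such that
\begin{itemize}
\item every entry of $G$ has multiplicity at least $s_\xi$ at every $\xi\in\F_p^3$;
\item $\omega_\ell\cdot G$ vanishes identically on $\ell$, for every $\ell\in\cL$.
\end{itemize}
The first requirement is $R\sum_{j<s_\xi}V_j$ linear conditions at $\xi$. Once it holds, the restriction of $\omega_\ell\cdot G$ to $\ell$ has prescribed zeros at the $p$ rational points of $\ell$. So $\ell$ imposes at most $\sum_{\xi\in\ell\cap\F_p^3}(\kappa_1-s_\xi)$ further conditions.

Note that $RV_j-N(\xi)\ge\frac R2((j+1)^2-\rho(\xi)^2)$. By \eqref{eq:hyp}, the total number of conditions is at most
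\[
\sum_\xi\Big(R\sum_{j<\kappa_1}V_j-\sum_{j=s_\xi}^{\kappa_1-1}\big(RV_j-N(\xi)\big)\Big)\le Rp^3\Big(\binom{\kappa_1+2}{3}-\kappa_1^2\Big)\le\frac{R(\kappa_1p)^3}{6}.
\]
This is less than the number $R\binom{\kappa_1p+2}{3}$ of coefficients, so $G$ exists.

Let $m_\xi\ge\kappa_0$ be the least multiplicity at $\xi$ of an entry of $G$. By \eqref{eq:SZ}, $\Av m_\xi\le\kappa_1$. The coefficient of $\tau^{m_\xi}$ in $G(\xi+\tau(1,v))$ is a non-zero vector $P(v)$ of degree at most $m_\xi$, with $\omega_\ell\cdot P(v_\ell)=0$ for all $\ell$ through $\xi$. Lemma~\ref{lem:local} therefore gives $N(\xi)-\delta(\xi)<RV_{m_\xi}$. Hence $\rho(\xi)^2\le(m_\xi+2)^2+2\delta(\xi)/R$. Since $m_\xi\gg k$,
\[
\max(\kappa_0,\rho(\xi))\le m_\xi+2+O(\delta(\xi)/k).
\]
Now average over $\xi$ and apply Proposition~\ref{prop:cones}.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:var}}
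By Proposition~\ref{prop:rich}, the proper points with $N(\xi)\ge\max(2,C_1k^2)$ contribute $O(n^3\log2n)$. If $k$ is bounded, the others contribute $O(p^3)=O(n^3)$. So assume that $k$ is large. Where $N<C_1k^2$, we have $(N-k^2)^2\ll k^2(\rho-\rho_0)^2$. It thus suffices to prove
\begin{equation}\label{eq:goal}
\Av(\rho-\rho_0)^2\ll k\log k .
\end{equation}

\emph{Upper deviations.} For $\sqrt{\rho_0}\le u\le\rho_0$, take $\kappa_0=\lceil\rho_0+u\rceil$ and $\kappa_1=\kappa_0+\lceil16\rho_0/u\rceil\le4\rho_0$. Each term in \eqref{eq:hyp} has average at least $j^2-\rho_0^2\ge2\rho_0u$. So Claim~\ref{claim} applies, and
\[
\Av(\rho-\rho_0-u)_+\ll k/u+\log k .
\]
It follows that the left side is $O(\sqrt k)$ for $0\le u\le\sqrt{\rho_0}$, and $O(\log k)$ for $u\ge\rho_0$. Integrating over $0\le u\le\sqrt{C_1}\rho_0$ shows that the points with $N<C_1k^2$ contribute $O(k\log k)$ to $\Av(\rho-\rho_0)_+^2$.

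The sum of $N$ over the other proper points is $O(n^3/k^2)$, by Proposition~\ref{prop:rich}. Over the improper points it is at most $2n^2$. Both quantities are $O(kp^3)$. Thus
\begin{equation}\label{eq:upper}
\Av(\rho-\rho_0)_+\ll\sqrt k,\qquad\Av(\rho-\rho_0)_+^2\ll k\log k .
\end{equation}

\emph{Lower deviations.} From $\Av\rho^2=\rho_0^2$ and \eqref{eq:upper},
\[
\rho_0-\Av\rho\le\rho_0^{-1}\Av(\rho_0^2-\rho^2)_+=\rho_0^{-1}\Av(\rho^2-\rho_0^2)_+\ll\sqrt k .
\]
Take $\kappa_0=\lceil\rho_0/3\rceil$ and $\kappa_1=\lfloor\rho_0-C\sqrt k\rfloor$, with the constant $C$ so large that the conclusion of Claim~\ref{claim} is false. Then \eqref{eq:hyp} is false as well. For large $k$ we have $\kappa_1\ge2\kappa_0$, and so
\[
\sum_{j=\kappa_0+1}^{\kappa_1}(j^2-\rho^2)_+\ge\kappa_0\int_{\kappa_1/2}^{\kappa_1}(s-\rho)_+\,ds\ge\frac{\kappa_0}{4}(\kappa_1-\rho)_+^2 .
\]
Hence $\Av(\kappa_1-\rho)_+^2\ll k$, and therefore $\Av(\rho_0-\rho)_+^2\ll k$. With \eqref{eq:upper}, this proves \eqref{eq:goal}.\qed

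\section{Proofs of Theorems~\ref{thm:iso}, \ref{thm:pinFp} and~\ref{thm:pinF}}

\begin{prop}\label{prop:iso}
Let $A,B\subset\F^2$, with $n=|A|\le p^{4/3}$ and $m=|B|\ge n$. Then
\[
\cT(B,A)\ll mn^2/p+mn+m^{2/3}n\,(\cE(A)+n^3)^{1/6}.
\]
\end{prop}

By Minkowski's inequality, $\cT(B,A)^{1/2}$ is subadditive over disjoint unions in $A$. We use this twice.

\subsection{Removing rich lines and circles}
To prove the proposition we work over $\Fb$. Split $A$ into the points on lines $z=\text{const}$ containing more than $\sqrt n$ points of $A$, and the rest. The first part has at most $\sqrt n$ points on each line $w=\text{const}$. We treat the parts separately, keeping $n$ as an upper bound for their sizes. So we may assume that
\begin{equation}\label{eq:pencil}
\text{in one of the two isotropic directions, no line has more than $\sqrt n$ points of $A$.}
\end{equation}

Call a non-isotropic line, or a circle of non-zero radius, \emph{rich} if it contains at least $4\sqrt n$ points of $A$. Two such curves share at most two points. By inclusion-exclusion, any collection of at most $\sqrt n+1$ rich curves $\gamma$ has $\sum|A\cap\gamma|\le4n/3$, and hence at most $\sqrt n/3$ members. So this bound holds for the sum over all rich curves.

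At most $mn$ triangles $(b,a,a')$ have $a=a'$. If $a,a'$ lie on a rich curve $\gamma$, then $b$ and $a$ leave at most two choices for $a'$, unless $b$ is the centre of $\gamma$. So such triangles number $O(mn+n^2)=O(mn)$.

In all remaining triangles $d(a,a')\ne0$, since an isotropic line meets a circle of non-zero radius at most once. So $b$ lies on the axis of the reflection exchanging $a$ and $a'$. For a non-isotropic line $\ell$, let $\mu(\ell)$ count the ordered pairs of distinct points of $A$ which are symmetric about $\ell$ and do not lie on a common rich curve. Then $\mu(\ell)\le n$, $\sum\mu(\ell)\le n^2$, and
\begin{equation}\label{eq:T}
\cT(B,A)\ll mn+\sum_\ell\mu(\ell)\,|B\cap\ell| .
\end{equation}

\subsection{Bounding the bisector energy}

\begin{claim}\label{claim:bis}
We have $\sum_\ell\mu(\ell)^2\ll\cB$, where $\cB=n(\cE(A)+n^3)^{1/2}$.
\end{claim}

\begin{proof}
This is the point-plane reduction of \cite{MPPRS}, written in coordinates. The sum counts pairs $(a,a')$, $(c,c')$, neither on a rich curve, which are exchanged by the same reflection. If $d(a,c)=d(a,c')=0$, then $d(a',c)=0$ too, which leaves two choices for $c$. So, at the cost of $O(n^2)$ and a factor of two, we may assume that $(a,c),(a',c')\in S_r$ for some $r\ne0$.

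Fix $r$. Represent a segment $(a,c)$ of length $r$ by the point
\[
(\alpha,\beta,\gamma)=(1/s,\ rz_a/s,\ w_a),\qquad s=z_c-z_a .
\]
This is a bijection onto $\{\alpha\ne0\}$. A reflection taking $(a,c)$ to $(a',c')$ must have $u=ss'/r$, and it exists if and only if $z_{a'}-z_a=u(w_a-w_{a'})$. This condition reads
\[
\alpha\beta'-\beta\alpha'=\gamma-\gamma' .
\]
It says that the point of $(a,c)$ lies in a plane $\Pi(a',c')$, and distinct segments give distinct planes. We thus have $|S_r|$ points and $|S_r|$ planes. As two circles of radius $r$ share at most two points, $|S_r|\ll n^{3/2}\le p^2$. Forbid the lines which contain at least $4\sqrt n$ of the points or lie in at least $4\sqrt n$ of the planes.

We check that none of our incidences is lost. Suppose that a forbidden line $M$ passes through the point of $(a,c)$ and lies in $\Pi(a',c')$. In isotropic coordinates, $a=(\beta/(r\alpha),\gamma)$ and $c=a+(1/\alpha,r\alpha)$. So if $\alpha$ is constant on $M$, then $M$ represents the translates of $(a,c)$ in one direction. Otherwise it represents the rotations of $(a,c)$ about one point $o$.

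If $M\subset\Pi(a'',c'')$, then each of these translations or rotations is a product of two reflections, one of which takes $(a,c)$ to $(a'',c'')$. The axis of that reflection is therefore orthogonal to the direction, or passes through $o$. This applies in particular to $(a',c')$. Since $M$ is forbidden, $A^2$ contains at least $4\sqrt n$ images of $(a,c)$, either all under the translations or rotations, or all under such reflections.

In the translation case, the line $aa'$ is then rich. In the rotation case, if $d(a,o)\ne0$, the circle about $o$ through $a$ and $a'$ is rich; likewise if $d(c,o)\ne0$. If $d(a,o)=d(c,o)=0$, then $a$ and $c$ differ from $o$ and lie on different isotropic lines through it. Both of these lines then contain at least $4\sqrt n$ points of $A$, contrary to \eqref{eq:pencil}. So no such $M$ exists.

By Theorem~\ref{thm:PP} and the Cauchy--Schwarz inequality,
\[
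\sum_\ell\mu(\ell)^2\ll n^2+\sum_{r\ne0}\big(|S_r|^{3/2}+\sqrt n\,|S_r|\big)\ll n\,\cE(A)^{1/2}+n^{5/2}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proofs}
Let $l_j$ be the number of lines with $\mu(\ell)\ge j$. By Claim~\ref{claim:bis}, $l_j\ll\min(n^2/j,\cB/j^2)$. Splitting the sum at $j=\cB/n^2$ gives $\sum_jl_j^{2/3}\ll(n^2\cB)^{1/3}$. Applying Theorem~\ref{thm:ST} for each $j\le n$, we obtain
\[
\sum_\ell\mu(\ell)\,|B\cap\ell|\ll m^{2/3}(n^2\cB)^{1/3}+mn+n^2+mn^2/p .
\]
With \eqref{eq:T}, this proves Proposition~\ref{prop:iso}.

The second bound of Theorem~\ref{thm:iso} follows, because Theorem~\ref{thm:var} gives $\cE(A)\ll n^4/p+n^3\log^2n$. For the first, partition $A$ into $O(\log n)$ regular sets $A_j$ of sizes $n_j\le p/\sqrt{C_1}$. By \eqref{eq:small}, Proposition~\ref{prop:iso} and H\"older's inequality,
\[
\cT(A,A)^{1/2}\ll\sum_j\big(nn_j+n^{2/3}n_j^{3/2}\log^{1/6}n\big)^{1/2}\ll n^{13/12}\log^{1/3}n .
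\]

In Theorems~\ref{thm:pinFp} and~\ref{thm:pinF}, the set $A$ does not lie on an isotropic line. If such a line contains more than $n/4$ points of $A$, they are at distinct distances from any point of $A$ off the line, and we are done. Otherwise each $b\in A$ is at non-zero distance from at least $n/2$ points of $A$. The Cauchy--Schwarz inequality then gives $\Dpin(A)\ge n^3/(4\cT(A,A))$, and both theorems follow from Theorem~\ref{thm:iso}.

\appendix

\section{The zero estimate}\label{app}

We prove Proposition~\ref{prop:zero}. For the intersection theory, see \cite{Ful}.

Let $\mathrm{Fl}$ be the smooth five-dimensional variety of pairs consisting of a line in $\PP^3$ and a point on it. It has an affine chart $U$ with coordinates $(t,x,v)$, or equivalently $(t,y,v)$, where $x=y+tv$. Let $H$ and $\Sigma$ be the hyperplane classes coming from $\PP^3$ and from the Pl\"ucker embedding of the Grassmannian. Then
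\begin{equation}\label{eq:chow}
H^4=0,\qquad H^3\Sigma^2=1,\qquad H^2\Sigma^3=H\Sigma^4=2,\qquad\Sigma^5=0 .
\end{equation}
The coordinates of $y$ and $v$ are ratios of Pl\"ucker coordinates with a common denominator. So the elements of $\cP(D,\kappa)$ are sections of $DH+\kappa\Sigma$. Also, the degree of a subvariety of $(y,v)$-space is at most its Pl\"ucker degree, which is what $\deg$ will mean for families of lines.

Let $W$ be an irreducible $m$-dimensional family of lines, and let $Y\subset\mathrm{Fl}$ be the closure of its preimage. If $m=0$, then $Y\cdot H=1$. If $m\ge1$, then $\deg W=Y\cdot H^2\Sigma^{m-1}$. If $m=3$, then also $\deg W=2\,Y\cdot H^3\Sigma$. If $m=2$, the number $Y\cdot H^3$ is the \emph{order} of $W$; it counts the lines of $W$ through a general point. Degree and order are added over components.

\begin{lem}\label{lem:zero}
Let $0\le\kappa\le D<p$ and $\bar\kappa=\kappa+1$. The lines on which a non-zero $F\in\cP(D,\kappa)$ vanishes lie in $W_0\cup W_1\cup W_2\cup W_3$, where $W_m$ is empty or of pure dimension $m$,
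\[
|W_0|\ll D^2\bar\kappa^2,\qquad\deg W_1\ll D\bar\kappa^2,\qquad\deg W_2\ll D\bar\kappa,\qquad\deg W_3\ll\kappa,
\]
and $W_2$ has order $O(\kappa^2)$.
\end{lem}

\begin{proof}
If $D=0$ there are no such lines. For $D\ge1$ we find families obeying these bounds, and a non-zero $F'\in\cP(\lfloor D/2\rfloor,\lfloor\kappa/2\rfloor)$ vanishing on all the remaining lines. The lemma then follows by iterating and summing geometric series.

Let $X=\partial_t+v_1\partial_{x_1}+v_2\partial_{x_2}$ be the derivative along lines. Fix rapidly increasing absolute constants $0=M_0<M_1<\dots<M_4$, and assume that $p>M_4$. Let $I_j$ be the ideal on $U$ generated by the $X^sF$ with $s\le M_j$. The class $\cA=DH+\bar\kappa\Sigma$ is very ample, and $\cA^5\ll D^3\bar\kappa^2$. Since $X^sF\in\cP(D,\kappa+s)$, the generators of $I_j$ are sections of $(M_j+1)\cA$.

Let $\Theta$ be a product of $5-i$ classes from $\{H,\Sigma,\cA\}$. The refined B\'ezout inequality states that
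\begin{equation}\label{eq:bez}
\sum_Y\operatorname{length}(\mathcal O_{U,Y}/I_j)\,(Y\cdot\Theta)\le(M_j+1)^i\,\cA^i\cdot\Theta ,
\end{equation}
where $Y$ runs over the closures of the irreducible components of $V(I_j)$ of codimension $i$. To see this, intersect successively with $i$ general linear combinations of the generators, first discarding at each step the components in the base locus. Discarding can only decrease the intersection numbers, as the classes are nef. At the generic point of $Y$, the combinations form a regular sequence, and their colength is at least that of $I_j$.

If $F$ vanishes on a line, the preimage of that line in $U$ lies in every $V(I_j)$. The largest dimension of a component of $V(I_j)$ containing it lies between $1$ and $4$, and does not increase with $j$. So, for some $j\le3$, it lies in a common component $Y$ of $V(I_j)$ and $V(I_{j+1})$. Let $\mathfrak p$ be the prime ideal of such a component.

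\smallskip
\textbf{Case 1:} $X\mathfrak p\subseteq\mathfrak p$. Then all the $X^sF$ vanish on $Y$. Since $D<p$, Taylor's formula shows that $F$ vanishes on the whole line belonging to each point of $Y$. As $Y$ is a component of $V(I_j)$, it is therefore the full preimage of a family of lines. Let $W_m$ be the union of the $m$-dimensional families obtained in this way. Apply \eqref{eq:bez} with $\Theta=H$, $H^2$, $H^2\Sigma$, $H^3\Sigma$ and $H^3$. By \eqref{eq:chow}, we get the bounds
\[
O(D^2\bar\kappa^2),\quad O(D\bar\kappa^2),\quad O(D\bar\kappa),\quad O(\bar\kappa),\quad O(\bar\kappa^2)
\]
for the five quantities in the statement. When $\kappa=0$, the variety $Y$ projects into a surface in $\PP^3$, so the last two quantities are zero.

\smallskip
\textbf{Case 2:} some $g\in\mathfrak p$ has $Xg\notin\mathfrak p$. Put $s=M_{j+1}-M_j$. The map
\[
f\longmapsto\sum_{i=0}^s(X^if)|_Y\,\frac{\tau^i}{i!}
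\]
is a ring homomorphism $\mathcal O_{U,Y}\to\Fb(Y)[\tau]/(\tau^{s+1})$. It kills $I_j$ but not $g^s$. As $g$ lies in the maximal ideal, the length in \eqref{eq:bez} exceeds $s$. Taking $\Theta=\cA^{5-i}$, we see that the components in this case have total degree
\[
\ll D^3\bar\kappa^2\sum_{j\le3}\frac{(M_j+1)^4}{M_{j+1}-M_j}
\]
in the embedding given by $\cA$. An irreducible projective variety of degree $b$ and dimension at most $4$ imposes at most $b+4\le5b$ conditions on linear forms. If the $M_j$ increase fast enough, the total number of conditions is therefore less than $D^3\bar\kappa^2/384$. By \eqref{eq:dim}, some non-zero $F'\in\cP(\lfloor D/2\rfloor,\lfloor\kappa/2\rfloor)$ vanishes on all these components.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
We may assume that $\kappa\le e$ and $D\bar\kappa\le n$, since the bound is otherwise trivial. We count the points of $A\times A$ in each $W_m$, using the linear coordinates $(a,c)$. Recall that $Ke=2n$ and $e\le4K$. First, $|W_0|\ll D\bar\kappa n$.

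\emph{Curves.} An irreducible curve $W$ projects, in one of the two factors, onto a dense subset of a plane curve $\Gamma$. If this projection has degree $b$, then $b\deg\Gamma\le\deg W$, and the fibre over $a$ has at most $b\mult_a\Gamma$ points. We have
\[
\sum_{a\in A}\mult_a\Gamma\le(K+e)\deg\Gamma .
\]
If $\Gamma\not\subseteq\cC$, this is B\'ezout's theorem. If $\Gamma\subseteq\cC$, it follows from regularity and the genus bound $\sum_{a\in\Gamma}(\mult_a\Gamma-1)\le(\deg\Gamma)^2$. So $W$ contains at most $5K\deg W$ pairs, and $W_1$ contains $O(D\bar\kappa^2K)=O(D\bar\kappa n)$.

\emph{Surfaces.} Let $W$ be a component of $W_2$. If $W\not\subseteq\cC\times\cC$, then its intersection with one of $\cC\times\Fb^2$ and $\Fb^2\times\cC$ is a curve of degree at most $e\deg W$. It contains at most $10n\deg W$ pairs, so these components contribute $O(D\bar\kappa n)$.

Otherwise $W=\Gamma\times\Gamma'$ for two components of $\cC$. Suppose that they are of the first kind. By \eqref{eq:line}, the slice $\iota t=-1$ of the preimage of $W$ maps to a plane of $\PP^3$ by $(a,c)\mapsto(2w_c,2w_a)$. The order of $W$ is at least the degree of this map, which is
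\[
\deg_z\Gamma\cdot\deg_z\Gamma'\ge\tfrac14\deg\Gamma\deg\Gamma' .
\]
For the second kind, use the slice $\iota t=1$. Since $W$ contains at most $K^2\deg\Gamma\deg\Gamma'$ pairs, these components contribute $O(\kappa^2K^2)=O(\kappa n^2/e)$.

\emph{Hypersurfaces.} The set $W_3$ is defined by a polynomial $P(a,c)$ of degree $O(\kappa)$. By regularity, $O(\kappa K)$ points $a\in A$ have $P(a,\cdot)\equiv0$. For any other $a$, there are $O(\kappa K)$ zeros $c\in A$. So $W_3$ contains $O(\kappa Kn)=O(\kappa n^2/e)$ pairs.
\end{proof}

\end{document}
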